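\documentclass[letterpaper,11pt]{article}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{microtype}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm}
\usepackage[noend]{algpseudocode}
\usepackage{fullpage}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\title{Edit Distance between Unrooted Trees in Min-Plus Product Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\myparagraph}{\paragraph*}
\newcommand{\eps}{\varepsilon}
\newcommand{\MP}{\mathsf{MP}}
\newcommand{\pen}{\mathsf{pen}}
\newcommand{\enc}{\mathsf{enc}}
\newcommand{\subtree}{\mathsf{subtree}}
\newcommand{\solve}{\textsc{Solve}}
\newcommand{\close}{\textsc{Close}}
\newcommand{\est}{\widetilde{\Delta}}
\newcommand{\down}[1]{\overrightarrow{#1}}
\newcommand{\up}[1]{\overleftarrow{#1}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
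\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{observation}[theorem]{Observation}

\begin{document}

\maketitle

\begin{abstract}
The edit distance between two plane trees is the cost of turning one into the other by contracting, uncontracting and relabeling edges. Dudek and Gawrychowski [ICALP 2018] computed it for unrooted trees of sizes $m\le n$ in $O(nm^2(1+\log\frac nm))$ time. The rooted case has since been reduced to min-plus product by Nogler et al.\ [STOC 2025], but for unrooted trees with arbitrary costs no subcubic algorithm was known. We solve the unrooted case in $O(\frac nm\MP(m))$ time, where $\MP(m)$ is a bound, growing at least as fast as $m^{2+\eps}$, on the time of an $m\times m$ min-plus product. With known algorithms for the product, this gives $O(nm^2)$ time combinatorially, $O(nm^{1.993})$ time for real costs, and $O(nm^{(1+\omega)/2+\eps})$ time for unit costs. The algorithm also finds the distances between subtrees, and we show that this task is as hard as $n/m$ products. Finally, we reduce $k$-Clique to tree edit distance with \emph{unit} costs, rooted or unrooted. Under the $k$-Clique conjectures, $O(nm^2)$ is then essentially optimal for combinatorial algorithms, and every algorithm needs $n^{\omega-o(1)}$ time when $m=n$. For unit costs, only the quadratic lower bound inherited from strings was known before.
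\end{abstract}

\section{Introduction}

The edit distance between two strings can be found in quadratic time~\cite{WF}, and a polynomial improvement would refute the Strong Exponential Time Hypothesis~\cite{BI}. Many objects that one would like to compare are ordered trees rather than strings, for instance secondary structures of RNA~\cite{SZ} or skeletons of planar shapes~\cite{SKK}. Tai~\cite{Tai} extended the edit distance to such objects. We study the variant for unrooted trees. Both trees are drawn in the plane and have labels on the edges, and we seek the cheapest way of turning one into the other by contracting, uncontracting and relabeling edges. This is the natural variant for shapes, which have no distinguished starting point.

For rooted trees of size $n$, Tai's $O(n^6)$ time was improved to $O(n^4)$ by Zhang and Shasha~\cite{ZS}, to $O(n^3\log n)$ by Klein~\cite{Klein}, and to $O(n^3)$ by Demaine et al.~\cite{DMRW}. For sizes $m\le n$ the last algorithm takes $O(nm^2(1+\log\frac nm))$ time, which is optimal in the class of decomposition algorithms. Klein's algorithm also handles unrooted trees, and Dudek and Gawrychowski~\cite{DG} showed that the bound of Demaine et al.\ can be attained for them as well.

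Later progress came from matrix products. Bringmann et al.~\cite{BGMW} proved that a truly subcubic algorithm for tree edit distance yields one for all-pairs shortest paths (APSP), or equivalently for min-plus product. Mao~\cite{Mao} used structured min-plus products to break the cubic barrier for rooted trees with unit costs. Nogler et al.~\cite{NPSVXY} then solved the rooted case with arbitrary costs in $\tilde O((n/m)^{1+o(1)}(\MP(m)+m^{2+o(1)}))$ time, where $\MP(m)$ is the time of an $m\times m$ min-plus product. For unit costs they obtained $n^{1+o(1)}m^{(1+\omega)/2}$ time, where $\omega<2.372$ is the matrix multiplication exponent~\cite{ADVXXZ}. Very recently, Alman and Vassilevska Williams~\cite{AVW} gave a truly subcubic algorithm for APSP, so the rooted case is now truly subcubic for arbitrary costs.

Two gaps remain. The first concerns unrooted trees. For arbitrary costs we know of no improvement on~\cite{DG}, and for unit costs the best bound is Pi\'oro's $O(n^{2.9417})$~\cite{Pioro}, well above the $O(n^{2.686})$ known for rooted trees. The second concerns lower bounds for unit costs. Hu, Nogler and Saha~\cite{HNS} derived hardness of the \emph{dynamic} problem from $k$-Clique. For the static problem nothing beyond the quadratic bound for strings is known, even for combinatorial algorithms, and it has been open whether trees are harder than strings at all~\cite{HNS,HKNS}.

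\myparagraph{Our contribution.}
We show that the edit distance between unrooted trees of sizes $m\le n$ can be computed in $O(\frac nm\MP(m))$ time (Theorem~\ref{th:main}). The reduction is deterministic and loses only a constant factor, provided that the bound $\MP(m)$ grows at least as fast as $m^{2+\eps}$. It gives the following running times (Corollary~\ref{co:times}).
\begin{itemize}
\item $O(nm^{1.993})$ for arbitrary real costs, the first subcubic bound for unrooted trees with such costs.
\item $O(nm^{(1+\omega)/2+\eps})\le O(nm^{1.686})$ for unit costs, as for rooted trees.
\item $O(nm^2)$ with the naive product. For $n\gg m$ this is below the lower bound for decomposition algorithms.
\end{itemize}
The algorithm also handles rooted trees, where it removes the polylogarithmic and $(n/m)^{o(1)}$ factors from the reduction of Nogler et al.

We complement it with two lower bounds. Like the algorithm of~\cite{DG}, ours fills a table of distances between subtrees. We show that $n/m$ products of size $\Theta(m)$ can be read off this table (Theorem~\ref{th:products}). So for $m=n$ the table and the min-plus product have the same exponent. The equivalence extends to small costs: constant integer costs correspond to products of matrices with constant differences between adjacent entries.

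Our second lower bound is for the distance itself, with unit costs and an alphabet of seven letters, for both rooted and unrooted trees (Theorem~\ref{th:clique} and Corollary~\ref{co:clique}). Under the $k$-Clique conjectures, there is no combinatorial $O(nm^{2-\eps})$ time algorithm for any polynomial relation between $n$ and $m$, and no $O(n^{\omega-\eps})$ time algorithm of any kind. This settles the combinatorial exponent of the problem, and separates trees from strings for general algorithms unless $\omega=2$. We do not close the remaining gap between $n^{\omega}$ and $n^{(3+\omega)/2}$ for unit costs.

The algorithm builds on several earlier ideas. We treat the Euler tour of one tree as a cyclic string, as Klein~\cite{Klein} did, and keep a matrix of distances to all of its substrings, as in~\cite{Chen,Mao,Pioro}. Recursing on the borders of rectangles in the alignment grid is the approach of Nogler et al.~\cite{NPSVXY}, and is related to Valiant's parser~\cite{Valiant}. The new ingredient is a single subproblem, defined for any two pieces of the trees, that reduces to itself. It makes no distinction between heavy and light edges or between the two directions of an edge, so the rootings need no special treatment. The price is that each smaller subproblem is solved several times. We can afford this by cutting the pieces into a large constant number of parts.

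\myparagraph{Roadmap.}
Section~\ref{se:prelim} fixes the notation, and Section~\ref{se:grid} restates the problem on a grid and cuts the trees into pieces. Section~\ref{se:pieces} describes the recursive procedure for two pieces, which Section~\ref{se:whole} applies to the whole trees. The lower bounds are in Section~\ref{se:lower}, which depends only on Section~\ref{se:prelim}.

\section{Preliminaries}\label{se:prelim}

The input consists of edge-labeled trees $T_1$ and $T_2$, with a cyclic order of the edges around every node. The size of a tree is its number of edges, and $n=|T_1|\ge m=|T_2|\ge1$. Contracting or uncontracting an edge $a$ costs $c_{del}(a)$, and giving $a$ the label of $b$ costs $c_{match}(a,b)$. The costs are finite, non-negative, determined by the labels and available in constant time. As in~\cite{DG}, every edge takes part in at most one operation. \emph{Unit costs} means that every operation that changes the tree costs $1$. Real costs are only added, subtracted and compared.

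\myparagraph{Matchings.}
Each edge has two \emph{darts}, one for each direction. The \emph{Euler tour} of a tree is the cyclic sequence of darts met on a walk around it, and contracting an edge erases its two darts from the tour. A \emph{matching} is an isomorphism between plane trees obtained from $T_1$ and $T_2$ by contracting some edges. Equivalently, it is a bijection between the darts of the remaining edges that preserves the cyclic order and sends opposite darts to opposite darts. For rooted trees the tours start at the roots and the linear order must be preserved. Matching $a$ with $b$ has weight
\[
w(a,b)=\max\{0,\;c_{del}(a)+c_{del}(b)-c_{match}(a,b)\},
\]
and the \emph{similarity} of the trees is the largest total weight of a matching. The edit distance equals the cost of contracting both trees minus their similarity. The truncation at $0$ is harmless, because a pair can always be dropped from a matching. From now on we work with similarities, and $c$ denotes an upper bound on all weights, integral if the costs are.

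\myparagraph{The table.}
Root both trees arbitrarily. For a dart $d=(u,v)$, let $\subtree(d)$ be the part of the tree that lies beyond $d$, rooted at $v$ as if $u$ were its parent. For an edge $a$ of $T_1$ and a dart $d$ of $T_2$, let $\Delta[a,d]$ be the similarity between the rooted subtree below $a$ and $\subtree(d)$. For trees of equal size, this is the information tabulated in~\cite{DG}.

\myparagraph{Matrix products.}
We write $(P\otimes Q)[i,j]=\max_x(P[i,x]+Q[x,j])$. Up to signs this is the min-plus product. A matrix has \emph{$c$-bounded differences} if any two horizontally or vertically adjacent entries differ by at most $c$. Let $\MP(s)$ bound the time needed to multiply two such $s\times s$ matrices, with integer entries if the costs are integers. In particular, any algorithm for the general min-plus product provides such a bound. We assume that
\begin{equation}\label{eq:regular}
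\MP(s)/s^{2+\eps}\text{ is non-decreasing for some fixed }\eps>0,
\end{equation}
which holds for every bound $s^\tau$ with $\tau>2$. Hidden constants may depend on $\eps$.

\section{Alignments and Pieces}\label{se:grid}

We first add $O(n)$ edges to $T_1$ and $O(m)$ edges to $T_2$, so that each tree has a single edge at the root and every edge has at most two child edges. All pairs that involve a new edge have weight $0$, so no similarity changes.

\myparagraph{The grid.}
Let $X$ be the Euler tour of $T_1$, and let $Y$ be the Euler tour of $T_2$ written twice. An \emph{arc} is a pair of positions $x<x'$ holding consecutive occurrences of the same edge. An edge has one arc in $X$ and three in $Y$. The arcs of $X$ do not cross, while those of $Y$ may.

A \emph{cell} is a pair $(x,y)$ of positions in $X$ and $Y$. A \emph{point} is a pair $p=(p_X,p_Y)$ of integers with $0\le p_X\le|X|$ and $0\le p_Y\le|Y|$. Points are compared coordinatewise, and $R(p,q)=(p_X,q_X]\times(p_Y,q_Y]$ is the possibly empty rectangle of cells between $p$ and $q$.

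\begin{definition}
A \emph{link} consists of an arc $(x,x')$ of $X$ and an arc $(y,y')$ of $Y$. Its \emph{ends} are the cells $(x,y)$ and $(x',y')$, and its weight is that of the two underlying edges. An \emph{alignment} is a set of links whose ends are distinct and form a chain that strictly increases in both coordinates.
\end{definition}

Since the arcs of $X$ do not cross, the ends of two links of an alignment never interleave along the chain. Writing $z^+=\max\{z,0\}$, define
\begin{align*}
\pen(p,q)&=c\,(p_X-q_X)^++c\,(p_Y-q_Y)^+,\\
D(p,q)&=(\text{largest weight of an alignment with all ends in }R(p,q))-\pen(p,q).
\end{align*}
The penalty vanishes for $p\le q$. It serves to give $D$ bounded differences everywhere, a device familiar from string comparison~\cite{Tiskin}.

The substrings of $Y$ of length $|Y|/2$ are the tours of the rootings of $T_2$. A matching can be cut open at the start of $X$ and at a suitable place in the tour of $T_2$, so the similarity of the unrooted trees is
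\begin{equation}\label{eq:answer}
\max_{0\le y<|Y|/2}D\big((0,y),(|X|,y+|Y|/2)\big).
\end{equation}
The term $y=0$ is the similarity of the rooted trees. For a link $\ell$ with ends $(x,y)$ and $(x',y')$, put $\Delta[\ell]=D((x,y),(x'-1,y'-1))$. The arc that begins at the first occurrence of a dart $d$ encloses the tour of $\subtree(d)$, so these values contain the table of Section~\ref{se:prelim}.

\begin{lemma}\label{le:D}
(i) Changing one coordinate of $p$ or $q$ by $1$ changes $D(p,q)$ by at most $c$. (ii) For all points $p,r,q$ we have $D(p,r)+D(r,q)\le D(p,q)$.
\end{lemma}
\begin{proof}
In (i), either the penalty stays the same and one interval gains or loses a position, which is used by at most one link, or the rectangle stays empty and the penalty changes by $c$.

In (ii), the union of optimal alignments for $(p,r)$ and $(r,q)$ is an alignment. The intervals $(p_X,r_X]$ and $(r_X,q_X]$ are disjoint and cover $(p_X,q_X]$. By the identity $z^+=z+(-z)^+$, the number of their positions outside $(p_X,q_X]$ is
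\[
(r_X-p_X)^++(q_X-r_X)^+-(q_X-p_X)^+=(p_X-r_X)^++(r_X-q_X)^+-(p_X-q_X)^+.
\]
The same holds in $Y$. Hence dropping the links with an end outside $R(p,q)$ loses at most $\pen(p,r)+\pen(r,q)-\pen(p,q)$.
\end{proof}

\myparagraph{Pieces.}
Consider a set of edges of one tree that is connected under the parent relation, so that it has a unique top edge. An \emph{exit} of the set is an edge outside it whose parent is inside. The set is a \emph{piece} if it has at most one exit or consists of a single edge. The subtrees of the exits, including the exits themselves, occupy one interval of the tour, called the \emph{hole}. Thus the positions of a piece form at most two maximal intervals in $X$, or at most four in $Y$. We call them the \emph{intervals} of the piece. The following partition is standard, see e.g.~\cite{Frederickson}.

\begin{lemma}\label{le:partition}
For $1\le t\le s$, a piece with at most $s$ edges can be partitioned in $O(s)$ time into at most $13s/t$ pieces with at most $t$ edges each.
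\end{lemma}
\begin{proof}
Assume that the piece has more than one edge. Go through it bottom-up, and mark an edge if it would otherwise be the top of a connected set of more than $t$ unmarked edges. This marks at most $s/t$ edges. Mark also the parent of the exit, if there is one, and then the lowest common ancestor of every two marked edges. In total $\mu\le2(s/t+1)\le4s/t$ edges are marked.

The parts are the single marked edges and the at most $2\mu+1$ components of unmarked edges. Every exit of a component is marked. If a component had two exits, it would contain their lowest common ancestor, which is marked too. So all parts are pieces.
\end{proof}

\section{\texorpdfstring{$O(\MP(s))$}{O(MP(s))} Algorithm for Two Pieces}\label{se:pieces}

Let $A$ be a piece of $T_1$ and $B$ a piece of $T_2$, each with at most $s$ edges. A \emph{block} of $(A,B)$ is a set of cells $I\times J$, where $I=(i,i']$ is an interval of $A$ and $J=(j,j']$ is an interval of $B$. There are at most $8$ blocks. The \emph{border} of the block consists of the points on the perimeter of $[i,i']\times[j,j']$. The \emph{frame} of $(A,B)$ is the union of the borders, and has $O(s)$ points.

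We will work with lower estimates. A matrix $M$ indexed by points is \emph{valid} if $M[p,q]\le D(p,q)$ for all its entries. We also keep a global table $\est$ indexed by links and initially zero, which is valid if $\est\le\Delta$.

\subsection{Routes}

An alignment passes through some blocks of $(A,B)$, and between them it may use links of other pieces. We summarize these intermediate parts by a matrix $M$ indexed by the frame.

\begin{definition}
A \emph{route} for $(A,B)$ is a sequence of points $p_1\le q_1\le p_2\le\dots\le p_h\le q_h$, $h\ge1$, together with an alignment, such that
\begin{itemize}
\item $p_t$ and $q_t$ lie on the border of a common block, with different blocks for different $t$, and
\item every end of a link lies in one of the rectangles $R(p_t,q_t)$.
\end{itemize}
The pairs $(p_t,q_t)$ are \emph{visits} and the pairs $(q_t,p_{t+1})$ are \emph{jumps}. The \emph{value} of the route is the weight of the alignment plus the sum of $M[q_t,p_{t+1}]$ over the jumps. The \emph{inner value} of one of its links is the same sum, restricted to the links and jumps that lie strictly between the ends of that link.
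\end{definition}

\begin{observation}\label{ob:sound}
If $M$ is valid, then the value of a route is at most $D(p_1,q_h)$, and the inner value of a link $\ell$ is at most $\Delta[\ell]$. Indeed, inserting an optimal alignment into the rectangle of every jump results in an alignment.
\end{observation}

The rest of this section proves the following lemma.

\begin{lemma}\label{le:solve}
There is a procedure $\solve(A,B,M,s)$ that, given a valid matrix $M$ on the frame of $(A,B)$, returns a valid matrix $M'\ge M$ and raises some entries of $\est$, keeping it valid. Afterwards, for every route, with values taken with respect to $M$:
\begin{enumerate}
\item[(a)] $M'[p_1,q_h]$ is at least the value of the route, and
\item[(b)] for every link $\ell$ of the route, $\est[\ell]$ is at least its inner value.
\end{enumerate}
The procedure runs in $O(\MP(s))$ time.
\end{lemma}

\subsection{Procedure}

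Let $\beta\ge2$ be a constant, fixed in Section~\ref{se:analysis}. If $s<\beta$, there are $O(1)$ routes. We enumerate them and make the updates required by (a) and (b), which preserves validity by Observation~\ref{ob:sound}.

Otherwise we use Lemma~\ref{le:partition} to partition $A$ into pieces $A_i$ and $B$ into pieces $B_j$ with at most $\lfloor s/\beta\rfloor$ edges each. This gives at most $26\beta$ pieces per tree. The blocks of the pairs $(A_i,B_j)$ are called \emph{small}. They tile the blocks of $(A,B)$, so their borders cover the frame of $(A,B)$. Let $z=O(\beta^2)$ be their number. We maintain a valid matrix $F$, indexed by all points on the borders of small blocks, whose entries only grow. Initially $F[p,q]=-\pen(p,q)$, raised to $M[p,q]$ wherever the latter is defined and larger.

\myparagraph{Concatenation.}
We need to \emph{square} $F$, that is, to raise every $F[p,q]$ to at least $\max_r(F[p,r]+F[r,q])$ while keeping $F$ valid. Cover the borders by $O(z)$ straight segments with at most $s$ points each. For every pair of segments, copy the corresponding submatrix of $F$ and replace the copy by the smallest matrix with $c$-bounded differences that dominates it. Two sweeps along each row and then along each column do this in $O(s^2)$ time. By Lemma~\ref{le:D}(i), the corresponding submatrix of $D$ has $c$-bounded differences, so the new copy is still valid. Now multiply the copies for every triple of segments, padding them to size $s\times s$ by repeating rows and columns, and raise $F$ to the results. They are valid by Lemma~\ref{le:D}(ii).

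The subroutine $\close(F)$ squares $\lceil\log_2(2z)\rceil$ times. After it, $F[r_0,r_l]$ is at least the sum of the earlier values $F[r_{t-1},r_t]$, for every sequence of points $r_0,\dots,r_l$ with $1\le l\le2z$.

\myparagraph{Order of the calls.}
Number the intervals of all pieces $A_i$ from left to right, and do the same for the pieces $B_j$. The \emph{height} of a small block is the sum of the numbers of its two intervals. The procedure works in rounds, as shown in Algorithm~\ref{alg:solve}.

\begin{algorithm}[ht]
\begin{algorithmic}[1]
\Function{Solve}{$A,B,M,s$}
\If{$s<\beta$} enumerate all routes, update $M$ and $\est$, and \Return $M$
\EndIf
\State partition $A$ and $B$, and initialize $F$
\State $\close(F)$ \Comment{round $-1$}
\For{$\rho=0,1,\dots,$ largest height} \Comment{round $\rho$}
  \For{each $(A_i,B_j)$ with two (possibly equal) blocks whose heights differ by $\rho$}
    \State $F_{ij}:=$ the restriction of $F$ to the frame of $(A_i,B_j)$
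    \State raise $F$ to $\solve(A_i,B_j,F_{ij},\lfloor s/\beta\rfloor)$
  \EndFor
  \State $\close(F)$
\EndFor
\State \Return the restriction of $F$ to the frame of $(A,B)$
\EndFunction
\end{algorithmic}
\caption{Processing a pair of pieces.}
\label{alg:solve}
\end{algorithm}

\subsection{Correctness}

We use induction on $s$. Validity is preserved throughout, so it remains to prove (a) and (b). Fix a route for $(A,B)$.

\myparagraph{Steps and runs.}
For every visit $(p_t,q_t)$, draw a monotone path from $p_t$ to $q_t$, made of horizontal, vertical and diagonal unit moves, that crosses diagonally every link end in $R(p_t,q_t)$. Cut the path into parts by staying in one small block, border included, for as long as possible. Each part starts and ends on the border of its small block. No small block is used twice, since the paths are monotone and different visits use different blocks.

These parts and the jumps of the route are called \emph{steps}. They form a sequence of at most $2z$ steps leading from $p_1$ to $q_h$, and each link end lies in one step. A \emph{run} is a sequence of consecutive steps, and it is \emph{closed} if no link has exactly one end in it. The \emph{value} of a closed run is the weight of its links plus the $M$-values of its jumps. A closed run from $p$ to $q$ is \emph{known} if $F[p,q]$ is at least its value.

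The initialization makes every empty run, and every single step without link ends, known. After a call to $\close$, every concatenation of previously known runs is known.

\myparagraph{Groups.}
Connect two steps if some link has an end in each. The connected components of the steps that contain link ends are called \emph{groups}. The two ends of a link belong to the same pair of edges, so all steps of a group lie in blocks of one pair $(A_i,B_j)$. The \emph{span} of a group is the run from its first step to its last, and its \emph{gaps} are the possibly empty runs between its consecutive steps.

The \emph{rank} of a link is the difference between the heights of the small blocks containing its ends. The rank of a group is the largest rank of its links.

\begin{lemma}\label{le:gaps}
The gaps and the span of a group $K$ are closed. Every link in a gap has rank smaller than the rank of $K$.
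\end{lemma}
\begin{proof}
Suppose that a link $\ell$ joins a step $S$ in a gap to a step $S'$ outside that gap. Neither step belongs to $K$. Of the two steps of $K$ that delimit the gap, one lies between $S$ and $S'$ and the other does not. As $K$ is connected, one of its links has exactly one end between $S$ and $S'$. This link interleaves with $\ell$, which is impossible. So the gaps are closed, and then so is the span.

The steps that contain link ends lie in distinct small blocks, and the ends form a chain. Hence the heights of these steps strictly increase. By connectivity, every gap is enclosed by some link of $K$, and that link has a larger rank than any link in the gap.
\end{proof}

We now show by induction on $\rho$ that \emph{after round $\rho$, every closed run whose links have rank at most $\rho$ is known}. For $\rho=-1$ such a run has no links, and the first call to $\close$ suffices.

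Let $\rho\ge0$, and let $K$ be a group of rank $\rho$ that belongs to the pair $(A_i,B_j)$. This pair is processed in round $\rho$. By Lemma~\ref{le:gaps} and the induction hypothesis, all gaps of $K$ are known by then. The steps and links of $K$ form a route for $(A_i,B_j)$ whose jumps lead over the gaps. With respect to $F_{ij}$, the value of this route is at least the value of the span of $K$, and the inner value of each of its links is at least its inner value in the original route. So the recursive call makes the span known and establishes (b) for the links of $K$.

Now take any closed run whose links have rank at most $\rho$. Its first step either has no link ends, or begins the span of a group, and that span is contained in the run. Removing this step or span leaves a closed run. Thus the run is a concatenation of steps without link ends and of spans of groups of rank at most $\rho$. All of these are known before the call to $\close$ that ends round $\rho$, so the run is known after it. This completes the induction.

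The sequence of all steps is a closed run, which gives (a). Every link belongs to a group, which gives (b).

\subsection{Analysis}\label{se:analysis}

A pair $(A_i,B_j)$ has at most $8$ blocks, so it is processed in at most $64$ rounds. Hence there are at most $\gamma\beta^2$ recursive calls, where $\gamma=64\cdot26^2$ does not depend on $\beta$. The remaining work consists of $\beta^{O(1)}$ products of size $s$ and $\beta^{O(1)}s^2$ other operations. The running time therefore satisfies
\[
t(s)\le\gamma\beta^2\,t(\lfloor s/\beta\rfloor)+\beta^{O(1)}\MP(s).
\]
Choose $\beta$ with $\beta^\eps\ge2\gamma$. By~\eqref{eq:regular} we have $\gamma\beta^2\,\MP(\lfloor s/\beta\rfloor)\le\MP(s)/2$, and so $t(s)=O(\MP(s))$. This proves Lemma~\ref{le:solve}.

\section{\texorpdfstring{$O(\frac nm\MP(m))$}{O((n/m)MP(m))} Algorithm for Unrooted Trees}\label{se:whole}

Let $s=|T_2|=\Theta(m)$. We treat $T_2$ as one piece, whose only interval is $Y$, and partition $T_1$ into $O(n/m)$ pieces with at most $s$ edges each. For an interval $I=(i,j]$ of $X$, define the matrix
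\[
S_I[y,y']=D((i,y),(j,y')),\qquad 0\le y,y'\le|Y|.
\]
It has $c$-bounded differences by Lemma~\ref{le:D}(i). We process the pieces bottom-up. For a piece $A$ we compute $S_I$, where $I=(i,j]$ is the interval occupied by the top edge of $A$ and its subtree.

\myparagraph{The hole.}
Suppose that $A$ has a hole $H=(i',j']$. If there is one exit, then $S_H$ is already available. If there are two, then $H$ is a concatenation of intervals $H_1$ and $H_2$ whose matrices are available. No arc leads from $H_1$ to $H_2$, so every alignment splits between them. Together with Lemma~\ref{le:D}(ii), this gives $S_H=S_{H_1}\otimes S_{H_2}$.

\myparagraph{The piece.}
Let $M=-\pen$ on the frame of $(A,T_2)$, except that $M[(i',y),(j',y')]=S_H[y,y']$ if there is a hole. This matrix is valid. We call $\solve(A,T_2,M,s)$ and claim that the result $M'$ contains $S_I$. For $y>y'$ the entry $S_I[y,y']$ equals minus the penalty, so it is correct from the start.

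For $y\le y'$, take an optimal alignment in $R((i,y),(j,y'))$. If there is no hole, it is a route with one visit. Otherwise each link has either both ends in $H\times Y$ or both ends in the two blocks of $(A,T_2)$. As the ends form a chain, there are $y\le y_1\le y_2\le y'$ such that all of them lie in
\[
R((i,y),(i',y_1))\;\cup\;R((i',y_1),(j',y_2))\;\cup\;R((j',y_2),(j,y')).
\]
Replace the middle part by a jump. We get a route with two visits whose value is at least the weight of the alignment. Lemma~\ref{le:solve}(a) and validity now give $M'[(i,y),(j,y')]=S_I[y,y']$.

Next, let $\ell$ be a link whose $X$-arc belongs to $A$. Apply the same argument, with $y=0$ and $y'=|Y|$, to $\ell$ together with an optimal alignment between its ends. The inner value of $\ell$ in the resulting route is at least $\Delta[\ell]$, so $\est[\ell]=\Delta[\ell]$ by Lemma~\ref{le:solve}(b).

\myparagraph{Time and space.}
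Each piece takes $O(\MP(m))$ time. The last piece yields $S_X$, from which we read the answer using~\eqref{eq:answer}. The matrices on the recursion stack of $\solve$ shrink geometrically and take $O(m^2)$ space in total. If at a piece with two exits we first process the exit with more pieces below it, then only $O(1+\log\frac nm)$ matrices $S_I$ are stored at any time. The table $\est$ does not influence the other computations, so it can be omitted when it is not wanted. We have proved the following.

\begin{theorem}\label{th:main}
Let $\MP$ satisfy~\eqref{eq:regular}. The edit distance between two unrooted (or rooted) trees of sizes $m\le n$, and the whole table $\Delta$, can be computed in $O(\frac nm\MP(m))$ time. Apart from the input, the table, and the workspace of the matrix product, the algorithm uses $O(n+m^2(1+\log\frac nm))$ space.
\end{theorem}

We combine this with two results on $s\times s$ min-plus products, both deterministic. Essayag and Zabokritskiy~\cite[Theorem~1.1]{EZ}, building on~\cite{AVW}, multiply arbitrary real matrices in $O(s^{2.9929729})$ time. Jin et al.~\cite{JPSX}, derandomizing Chi et al.~\cite{CDXZ}, multiply integer matrices in $s^{(3+\omega)/2+o(1)}$ time when the second matrix has non-decreasing rows with entries between $1$ and $O(s)$. For $c=O(1)$, an integer matrix with $c$-bounded differences takes this form after we add $cj$ to its $j$-th column and shift all entries by a constant. Both changes are easily undone in the product.

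\begin{corollary}\label{co:times}
The edit distance between unrooted trees of sizes $m\le n$ can be computed deterministically in $O(nm^2)$ time with the naive product, and in $O(nm^{1.993})$ time with a fast one, for arbitrary real costs. For integer costs bounded by a constant, it can be computed in $O(nm^{(1+\omega)/2+\eps})$ time for every $\eps>0$.
\end{corollary}

With the recently announced bound $\omega\le9/4$~\cite{OpenAI}, the last running time becomes $O(nm^{1.626})$.

\section{Lower Bounds}\label{se:lower}

Our algorithm is not a decomposition algorithm, and APSP is no longer believed to require cubic time. So the lower bounds transferred to unrooted trees in~\cite{DG} do not tell us whether Theorem~\ref{th:main} can be improved. We give two reductions that address this. Like Bringmann et al.~\cite{BGMW}, we use paths with leaves attached. In both reductions the leaves hang to the left of a path in one tree and to its right in the other. Matching an edge of one path with an edge of the other then selects two independent indices, and the leaves between neighboring paths force consecutive indices to agree.

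\subsection{The Table is as Hard as the Product}

\begin{theorem}\label{th:products}
The products of $r$ pairs of $s\times s$ matrices with $c$-bounded differences can be obtained, in $O(rs^2)$ additional time, from the table $\Delta$ of two trees of sizes $O(rs)$ and $O(s)$ with costs in $[0,16c]$. If $c$ and the entries are integers, then so are the costs.
\end{theorem}
\begin{proof}
Consider one pair $P_1,P_2$, shifted so that the entries are in $[0,2cs]$. The matrix $P'_t[i,j]=P_t[i,j]+c(2s-i-j)$ is non-increasing in both indices and has entries in $[0,4cs]$. Extend it to $1\le i,j\le2s+1$ by
\[
Q_t[i,j]=\min\big\{P'_t[\min(i,s),\min(j,s)],\;4c\,(2s+1-\max(i,j))\big\}.
\]
Then $Q_t$ is non-negative, non-increasing in both indices and has $4c$-bounded differences. It equals $P'_t$ for $i,j\le s$ and vanishes in the last row and column.

The tree $T_1$ has a path $a_{0,s},\dots,a_{0,1}$ going down from the root. At its lower end start two arms $a_{t,1},\dots,a_{t,2s}$, first $t=1$ and then $t=2$. The tree $T_2$ has the same three paths, with edges $b_{t,j}$. For all $1\le i,j\le s$ and $t\in\{1,2\}$ we attach the following leaves.
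\begin{itemize}
\item In $T_1$: a leaf of type $t$ at the upper endpoint of $a_{t,i}$, to the left of the arm, and a leaf of type $3$ at the lower endpoint of $a_{0,i}$, as the last child.
\item In $T_2$: a leaf of type $t+1$ at the upper endpoint of $b_{t,j}$, to the right of the arm, and a leaf of type $1$ at the lower endpoint of $b_{0,j}$, as the first child.
\end{itemize}
Two leaves of the same type have weight $2c$. For $t\in\{1,2\}$ we set $w(a_{t,i},b_{t,j})=Q_t[i,j]-Q_t[i+1,j+1]\in[0,8c]$. All other pairs have weight $0$. These weights arise from distinct labels with $c_{del}=8c$ and $c_{match}=16c-w$.

By telescoping and monotonicity, matched pairs on arm $t$ whose top pair is $(a_{t,i},b_{t,j})$ weigh at most $Q_t[i,j]$ in total. The diagonal $(i,j),(i+1,j+1),\dots$ attains this bound. We claim that the subtrees below $a_{0,i}$ and $b_{0,j}$ have similarity
\[
c(4s+i+j)+(P_1\otimes P_2)[j,i].
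\]
For any $x$, match the diagonal from $(j,x)$ on arm $1$ and the diagonal from $(x,i)$ on arm $2$. Before, between and after these diagonals we can match $j$, $x$ and $i$ leaves, respectively. The total weight is $c(4s+i+j)+P_1[j,x]+P_2[x,i]$.

Conversely, take a matching without pairs of weight $0$. Let $(i_t,j_t)$ be the indices of the top pair on arm $t$, each capped at $s$, or $(s,s)$ if there is no such pair. Arm $t$ contributes at most $P'_t[i_t,j_t]$. Below the top pair the two trees have leaves of different types, so these leaves are unmatched. Hence the leaves contribute at most $2c\,(\min(j,i_1)+\min(j_1,i_2)+\min(j_2,i))$. Since $2\min(u,v)=u+v-|u-v|$, the total is at most
\[
c(4s+i+j)+P_1[i_1,j_1]+P_2[i_2,j_2]-c\,(|j-i_1|+|j_1-i_2|+|j_2-i|).
\]
By bounded differences, this is at most $c(4s+i+j)+P_1[j,j_1]+P_2[j_1,i]$, which proves the claim.

For $r$ pairs, join $r$ copies of $T_1$ at the root and give each copy its own weights.
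\end{proof}

Every matrix has $c$-bounded differences for a large enough $c$. So, for $m=n$, Theorems~\ref{th:main} and~\ref{th:products} show that the table has the same exponent as the min-plus product. For constant integer costs it has the same exponent as the product of integer matrices with constant differences. Theorem~\ref{th:products} needs the whole table and a large alphabet. The next reduction needs neither.

\subsection{Unit Costs are Also Hard}

With unit costs, a matched pair has weight $2$ if the labels are equal and $1$ otherwise.

\begin{theorem}\label{th:clique}
Fix integers $d\ge1$ and $e\ge0$. Given a graph $G$ on $N$ vertices, we can construct in $O(N^{d+e+1})$ time a number $\theta$ and trees $T_1,T_2$ over seven labels, of sizes $\Theta(N^{d+e+1})$ and $\Theta(N^{d+1})$, with the following property. Their unit-cost similarity is at least $\theta$ if and only if $G$ has a clique of size $3d+e$. This holds both when the trees are rooted and when they are unrooted.
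\end{theorem}

We follow the usual practice of viewing a large clique as a triangle of smaller ones~\cite{ABV}. Let $U_1,\dots,U_h$ be all sets of $d$ vertices, and let $Z$ range over all sets of $e$ vertices. If $U$ is a clique, let $\Gamma(U)$ be the set of vertices adjacent to all of $U$, and otherwise let $\Gamma(U)=\emptyset$. Then $G$ has a clique of size $3d+e$ if and only if there are $Z$ and $x_1,x_2,x_3$ with
\begin{equation}\label{eq:clique}
U_{x_t}\subseteq\Gamma(Z\cup U_{x_{t+1}})\qquad\text{for }t=1,2,3.
\end{equation}
Here and below the index $t$ is taken modulo $3$.

For a set $U$ of vertices, the string $\enc(U)$ lists, for each vertex in turn, $10$ if the vertex is in $U$ and $0$ if it is not. All these strings have exactly $N$ zeros. Hence $\enc(U)$ is a subsequence of $\enc(U')$ if and only if $U\subseteq U'$.

\myparagraph{Construction.}
Put
\[
g=N+d,\qquad W=2g+1,\qquad L=hW,\qquad K=6(hg+3L),\qquad\theta=10K+15L+6g.
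\]
The labels $0,1$ are \emph{ordinary}, and $\#_0,\#_1,\#_2,\#_3,\$$ are \emph{special}. We describe trees by their Euler tours. A plain letter denotes an edge to a leaf, which we simply call a leaf. For a string $u$, the symbol $\down u$ denotes a descent along a path whose labels spell $u$, and $\up u$ denotes the return along that path. Let $f=(01)^W$, a sequence of $2W$ leaves. This alternating padding is in the spirit of the alignment gadgets for strings~\cite{BK}.

A \emph{body} consists of three arms $t=1,2,3$, placed in this order around a central node. With $u_i=\enc(U_i)$, a string of length $g$, arm $t$ of the \emph{small body} is
\[
f\,\down{u_1}\;f\,\down{u_2}\cdots f\,\down{u_h}\quad\#_t^K\;1^L\quad\up{u_h}\cdots\up{u_2}\;\up{u_1}.
\]
With $v_j=\enc(\Gamma(Z\cup U_j))$, arm $t$ of the \emph{body of $Z$} is
\[
\down{v_1}\;\down{v_2}\cdots\down{v_h}\quad0^{2L}\;\#_t^K\;0^L\quad\up{v_h}\,f\cdots\up{v_2}\,f\;\up{v_1}\,f.
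\]
The paths spelling $u_i$ or $v_j$ are the \emph{segments} of the arm, and together they form its \emph{spine}. Every body also has a \emph{handle}. This is a path of $K$ edges labeled $\$$, attached at the far end of arm $3$ immediately after the leaves $\#_3^K$.

The root of $T_2$ has $K$ leaves $\#_0$, followed by the handle of the small body. The root of $T_1$ has $K$ leaves $\#_0$, followed by the handles of the bodies of all sets $Z$. The sizes and the construction time are as claimed. Note that $T_2$ has $5K$ special edges and $K/2$ ordinary ones.

\begin{lemma}\label{le:complete}
If \eqref{eq:clique} holds, then the rooted trees have a matching of weight $\theta$.
\end{lemma}
\begin{proof}
Match the special edges of $T_2$ with their counterparts at the root of $T_1$ and in the body and handle of $Z$, for weight $10K$. On arm $t$, match the segment $u_{x_t}$ with an equal subsequence of the segment $v_{x_{t+1}}$. The three arms give weight $6g$.

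Consider the ordinary leaves met between $\#_{t-1}^K$ and $\#_t^K$ on the tours of the two bodies. The ascent on arm $t-1$ and the descent on arm $t$ through the matched segments cut them into three stretches. With $x=x_t$, these are
\[
\begin{array}{lccc}
\text{in }T_2:&1^L,&f^x,&f^{h-x},\\[2pt]
\text{in }T_1:&0^Lf^{h-x},&f^x,&0^{2L}.
\end{array}
\]
We match all these leaves of $T_2$ within their stretches. In the first stretch, match the last $(h-x)W$ of them with the ones and the others with $0^L$, for weight $L+(h-x)W$. The second stretch gives $4xW$ and the third gives $3(h-x)W$. The sum is $5L$ for each $t$, so the total weight is $\theta$.
\end{proof}

\begin{lemma}\label{le:sound}
If the unrooted trees have a matching of weight at least $\theta$, then \eqref{eq:clique} holds for some $Z,x_1,x_2,x_3$.
\end{lemma}
\begin{proof}
For every special label, some two edges with that label are matched. Otherwise the special edges of $T_2$ would contribute at most $9K$ and the ordinary ones at most $K$, which is less than $\theta$ in total. Choose one such pair for each special label.

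A matching preserves the way in which a matched edge separates the other matched edges. The chosen $\$$-edge of $T_1$ lies on the handle of some $Z$. In $T_2$, the chosen $\$$-edge separates the body from the chosen $\#_0$-leaf. So edges of the small body can only be matched into the body and handle of $Z$. In both trees, the edges that separate the chosen $\#_t$-leaf from the other two chosen leaves of the body are exactly the spine edges of arm $t$. Therefore the spine edges of arm $t$ can only be matched with each other, in the same order and direction.

Let $\sigma$ be the weight of the matched spine edges. Let $\lambda$ be the number of $0$-leaves of $T_2$ that are not matched to a $0$-leaf, plus the number of $1$-leaves of the body of $Z$ that are not matched to a $1$-leaf. The tree $T_2$ has $9L$ ordinary leaves, of which $3L$ are labeled $0$, and the body of $Z$ has $3L$ leaves labeled $1$. So the ordinary leaves of $T_2$ contribute at most $9L+6L-\lambda$. The special edges contribute at most $10K$, and thus $\sigma-\lambda\ge6g$.

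Suppose that $k_t$ segments on arm $t$ of $T_2$ contain matched edges. Between the descents along the first and the last of these edges, the tour of $T_2$ passes at least $(k_t-1)W$ leaves labeled $0$. The corresponding part of the tour of $T_1$ passes no leaves at all. Hence
\[
6g\le\sigma-\lambda\le\sum_{t=1}^3\big(2g\,k_t-W(k_t-1)^+\big).
\]
Since $W>2g$, each term is at most $2g$, with equality only for $k_t=1$. We conclude that $k_t=1$ for all $t$, that $\sigma=6g$, and that $\lambda=0$. So on arm $t$, all edges of a single segment $u_{x_t}$ are matched to edges with equal labels.

Their partners lie in a single segment $v_{y_t}$. Otherwise the tour of $T_1$ would pass $1$-leaves while ascending between two of them, where the tour of $T_2$ passes no leaves, contradicting $\lambda=0$. Thus $u_{x_t}$ is a subsequence of $v_{y_t}$, which means that $U_{x_t}\subseteq\Gamma(Z\cup U_{y_t})$.

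Finally, follow both tours from the ascent along a matched spine edge of arm $t$ to the descent along a matched spine edge of arm $t+1$. The leaves passed are $f^{x_{t+1}}$ in $T_2$ and $f^{y_t}$ in $T_1$, and they can only be matched with each other. As $\lambda=0$, the zeros give $x_{t+1}\le y_t$ and the ones give $y_t\le x_{t+1}$. So $y_t=x_{t+1}$, and \eqref{eq:clique} holds.
\end{proof}

A matching of the rooted trees is also a matching of the unrooted trees, so Lemmas~\ref{le:complete} and~\ref{le:sound} prove Theorem~\ref{th:clique}. Moving each label to the lower endpoint of its edge and removing the root turns the rooted instance into one of the usual edit distance between node-labeled forests.

The $k$-Clique conjectures (see~\cite{ABV}) state that, for every $\eps>0$ and all large enough $k$, cliques of size $k$ cannot be detected in $O(N^{(1-\eps)\omega k/3})$ time, nor in $O(N^{(1-\eps)k})$ time by a combinatorial algorithm. As usual, ``combinatorial'' is an informal term that excludes fast matrix multiplication. Our reduction is combinatorial.

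\begin{corollary}\label{co:clique}
Assume the $k$-Clique conjectures and let $\eps>0$. Unit-cost edit distance between rooted or unrooted trees over seven labels cannot be computed in $O(n^{\omega-\eps})$ time. For every rational $\alpha\ge1$, no combinatorial algorithm computes it in $O(nm^{2-\eps})$ time on instances with $n=\Theta(m^\alpha)$.
\end{corollary}
\begin{proof}
We may assume that $\eps\le1$. For the first claim take $e=0$. The algorithm would detect cliques of size $k=3d$ in $O(N^{(\omega-\eps)(d+1)})$ time. For the second, take $d$ such that $e=(\alpha-1)(d+1)$ is an integer. The algorithm would detect cliques of size $k=3d+e$ in time
\[
O\big(N^{d+e+1+(2-\eps)(d+1)}\big)=O\big(N^{k+3-\eps(d+1)}\big).
\]
In both cases $k=\Theta(d)$, and letting $d$ grow contradicts the conjecture.
\end{proof}

\end{document}
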